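\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\olog}{\omega^{\mathrm{log}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\newterm}{\textsf}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\fold}{fold}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Spec}{Spec}
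\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Fundamental factorization of an LG orbifold]{Fundamental Factorization of a\\ Landau--Ginzburg Orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a canonical fundamental factorization for every gauged linear sigma model with proper critical locus and a good lift, for every stability parameter, and also for Landau--Ginzburg orbifolds with no linear presentation. It is the kernel of a Fourier--Mukai functor to the bounded derived category of the moduli space of curves. For convex hybrid models it recovers the functor of Ciocan-Fontanine, Favero, Gu\'er\'e, Kim and Shoemaker. We prove a gluing formula for the kernels, and show that they are invariant, up to an explicit determinant line, under nonlinear Kn\"orrer correspondences. In particular, they compute the derived Gromov--Witten theory of any smooth critical locus on which the R-charge acts trivially.
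\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background}
A \newterm{gauged linear sigma model} (GLSM) consists of a GIT quotient $X$ of a vector space, a function $w$ on $X$ with proper critical locus, and a one-parameter group of symmetries, the R-charge, which rescales $w$. Its curve counting theory is meant to contain both the Gromov--Witten theory of complete intersections and the FJRW theory of singularities. Fan, Jarvis and Ruan \cite{FJR} constructed the moduli spaces and defined invariants for insertions of compact type.

For an isolated singularity, Polishchuk and Vaintrob \cite{PV} obtained the invariants from a matrix factorization, and hence from a functor. Ciocan-Fontanine, Favero, Gu\'er\'e, Kim and Shoemaker \cite{CFGKS} extended this to \emph{convex hybrid models}. Their \emph{fundamental factorization} is a Koszul factorization on a smooth space containing the moduli space. The hybrid and convexity hypotheses are used to build that space and to write down the factorization on it. They recover the Gromov--Witten invariants of zero loci in smooth convex GIT quotients, and prove that the invariants of an abelian affine phase do not depend on its presentation.

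Later work removed these hypotheses in cohomology and in $K$-theory. Favero and Kim \cite{FK} construct a cohomological field theory for general GLSMs. They take the localized Chern character of a factorization with non-quasi-coherent components on a possibly non-separated ambient space. Cao, Toda and Zhao \cite{CTZ}, and Choa and Oh \cite{CO}, construct homomorphisms of Grothendieck groups for shifted Lagrangians. The first of these papers proves a gluing formula and raises the question of a categorical lift. The second proves compatibility with Kn\"orrer periodicity. For $w=0$, Gromov--Witten theory was categorified by Mann and Robalo \cite{MR}; see also Kern \cite{Ke}. To our knowledge, for $w\neq0$ the functors have not been constructed beyond convex hybrid models.

\subsection{Construction}
We construct the functors without either hypothesis (Theorem~\ref{t:main}). The target can be any GLSM with a good lift, with any quasimap stability. It can also be a \emph{Landau--Ginzburg orbifold}, which need not be a quotient of a vector space. The kernel involves no choices. For stable maps it therefore does not depend on the presentation of the target, in any phase and for any gauge group.

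The definition is short. On the derived moduli space, the residue theorem gives a nullhomotopy of the sum of the values of $w$ at the markings. This makes the pushforward of the structure sheaf into a factorization. The moduli space is not proper, so the components of this factorization are not coherent. The main point is a finiteness theorem (Theorem~\ref{t:finite}) which shows that it is nevertheless a direct summand of a coherent factorization. No global ambient space is needed.

We also prove a gluing formula (Theorem~\ref{t:glue}). On a boundary divisor of $\Mbar_{g,r}$, the kernel has a finite filtration whose graded pieces are obtained by contracting smaller kernels. This is a categorical form of the splitting axiom of quantum $K$-theory. It allows broad and orbifold nodes.

\subsection{Comparisons}
For convex hybrid models we recover the factorization of \cite{CFGKS} (Proposition~\ref{p:old}). Our main comparison, Theorem~\ref{t:knorrer}, concerns two targets related by a correspondence that looks locally like adding $\sum x_ky_k$ to the potential. No global linear structure is assumed, and the critical locus may be singular. We prove that the two kernels agree up to a determinant line bundle. It follows that the kernel is that of Gromov--Witten theory, with a determinant twist, whenever the critical locus is smooth and the R-charge acts trivially on it (Corollary~\ref{c:GW}). The normal charges can be arbitrary integers.

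\subsection{Future work}
Some questions are left open. We do not treat the unit axiom. We do not prove that a Todd-corrected Hochschild realization of our functors gives the classes of \cite{FK}. Theorem~\ref{t:knorrer} is proved for stable maps and not for quasimaps. It also leaves out the smooth critical loci for which Kn\"orrer periodicity needs a Clifford twist, as in \cite{Te}.

\subsection{Structure of the paper}
In \S\ref{s:overview} we describe the targets and their moduli spaces. In \S\ref{s:fact} we prove the finiteness theorem and a local criterion for comparing two factorizations. The kernels are defined in \S\ref{s:FF}, where we also prove the gluing formula. The comparisons occupy \S\ref{s:comp}.

\subsection{Conventions and notations}
We work over $\CC$. Stacks are quasi-separated derived algebraic stacks, locally of finite type. Functors, fiber products and zero loci are derived, but critical loci are classical. A coherent complex is a bounded complex with coherent cohomology. The derived total space of a perfect complex $P$ is denoted $\tot P$.

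A morphism is \newterm{quasi-smooth} if its cotangent complex is perfect of Tor-amplitude $\geq-1$. It then has finite Tor-dimension. Any morphism from a quasi-smooth stack to a smooth stack is quasi-smooth. A quasi-smooth stack is Gorenstein, and its structure sheaf is locally bounded. A stack of finite type with affine stabilizers has finite cohomological dimension for quasi-coherent sheaves \cite[Theorem 1.4.2]{DG}. Pushforward between such stacks therefore preserves boundedness and satisfies base change and the projection formula.

\section{Overview of the construction}\label{s:overview}

\subsection{Input data}
Let $L$ denote the weight one line bundle on $B\Gm$, and also its pullback to any stack over $B\Gm$. Recall that a \newterm{nice quotient stack} is the quotient, by a reductive group, of a noetherian scheme with an ample family of equivariant line bundles.

\begin{definition}\label{d:LG}
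A \newterm{Landau--Ginzburg (LG) orbifold} is a smooth separated Deligne--Mumford stack $X$ with quasi-projective coarse space, together with an action of $\Gm$ and a function $w$ of weight one, such that:
\begin{enumerate}
\item $\cX:=[X/\Gm]$ is a nice quotient stack;
\item $Z:=\Crit(w)$ is proper, and $\Gm$ fixes every point of its coarse space $\underline Z$.
\end{enumerate}
\end{definition}

We view $w$ as a section of $L$ on $\cX$ and put $\cZ=[Z/\Gm]$. Since $X$ is a stack, local coordinates may have fractional weights. We call these weights \newterm{charges}.

Let $(V,G,\CC^*_R,\theta,w)$ be a GLSM with proper critical locus and a good lift $\nu$, as in \cite[\S1.1]{CFGKS}, and let $\Gamma=G\cdot\CC^*_R$. Then $X=[V^{ss}/G]$, with its action of $\Gamma/G=\Gm$, is an LG orbifold with $\cX=[V^{ss}/\Gamma]$. To check (2), note that the $\Gamma$-invariant sections of a power of $\nu$ define a finite invariant map from $\underline Z$ to a projective space.

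By a \newterm{target} we mean either an LG orbifold, or such a GLSM together with a stability parameter $\varepsilon\in\QQ_{>0}\cup\{0^+,\infty\}$.

\subsection{Moduli of Landau--Ginzburg maps}\label{ss:moduli}
Let $\fM$ be the smooth stack of prestable orbicurves of genus $g$ with $r$ gerbe markings, each equipped with a section. We write $\pi$ for the universal curve, $\Sigma$ for the divisor of markings, and $\olog=\omega(\Sigma)$.

Let $\Sec(\cX)$ be the derived stack whose $S$-points consist of such a curve $C\to S$, a line bundle $L_S$ on $S$, a representable map $u\colon C\to\cX$, and an isomorphism
\[
u^*L\cong\olog\otimes\pi^*L_S.
\]
The bundle $L_S$ makes it a stack over $B\Gm$. Its fiber is the usual stack of prestable LG maps, called R-maps in \cite{CJR}, and $\Sec(\cX)$ is the quotient of that stack by the R-charge. It is algebraic by \cite{HR,HLP}. Its tangent complex over $\fM\times B\Gm$ is $R\pi_*u^*T$, where $T=T_{\cX/B\Gm}$, so it is quasi-smooth. For a GLSM we use $[V/\Gamma]$ in place of $\cX$ in this definition.

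We now define a reduced locally closed substack $\cM_Z\subseteq\Sec(\cX)$. For an LG orbifold, fix $d\in H_2(\underline Z,\ZZ)$, and take the maps to $\cZ$ that induce a stable map of degree $d$ from the coarse curve to $\underline Z$. For a GLSM, take the $\varepsilon$-stable LG quasimaps of degree $d$ to the critical locus \cite{FJR}. When $\varepsilon=\infty$ the two notions of stability agree, because of the finite map on $\underline Z$ noted above.

\begin{lemma}\label{l:proper}
The stack $\cM_Z$ is proper and Deligne--Mumford over $B\Gm$.
\end{lemma}

\begin{proof}
For a GLSM this is \cite[Theorems 5.3.1 and 5.4.1]{FJR}. For an LG orbifold we use the argument of \cite{AJ} and \cite[\S4.3]{CFGKS}. We may give $Z$ its reduced structure and trivialize $L_S$. Then $\cZ\to\underline Z\times B\Gm$ is a relative coarse space.

Let $S=\Mbar_{g,r}(\underline Z,d)$. Its universal curve $C_S$ maps to $\underline Z\times B\Gm$ by the universal map and $\olog$. The pullback $\cZ_S\to C_S$ of $\cZ$ is a proper Deligne--Mumford stack over $S$ with relative coarse space $C_S$. Apart from the sections of the gerbes, our objects are the twisted stable maps to $\cZ_S/S$ whose coarse map is the identity of the pointed curve $C_S$. These form a proper Deligne--Mumford stack over $S$ by \cite[Theorem 1.4.1 and \S8.3]{AV}. Adding the sections preserves this property.
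\end{proof}

Choose a quasi-compact open substack $\cM\subseteq\Sec(\cX)$ that is Deligne--Mumford over $B\Gm$ and meets the closed locus of maps to the critical locus exactly in $\cM_Z$. For a GLSM we take the $\varepsilon$-stable locus. Put
\[
\cI=[IX/\Gm],\qquad \cY=[(IX)^r/\Gm],\qquad W=w\boxplus\dots\boxplus w .
\]
Since $\olog$ is canonically trivial along $\Sigma$, there is an evaluation map $\ev\colon\cM\to\cY$. For $2g-2+r>0$ there is also a stabilization map $\st\colon\cM\to\Mbar_{g,r}$.

\subsection{The main theorem}
We write $\D(\cY,W)$ for the derived category of factorizations, recalled in \S\ref{ss:fold}.

\begin{theorem}\label{t:main}
Fix any target, and $g,r,d$ with $2g-2+r>0$. Each perfect complex $\xi$ on $\cM$ determines a canonical object
\[
K_{g,r,d}(\xi)\in\D(\cY\times\Mbar_{g,r},-W)
\]
with the following properties.
\begin{enumerate}
\item It is the kernel of a Fourier--Mukai functor
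\[
\Phi^\xi_{g,r,d}\colon\D(\cY,W)\longrightarrow\D^b_{\mathrm{coh}}(\Mbar_{g,r}).
\]
\item It is unchanged when $\cM$ is shrunk, and it is a direct sum over the connected components of $\cM_Z$. For a GLSM with $\varepsilon=\infty$, the summands depend only on $\xi$ and the underlying LG orbifold.
\item For a convex hybrid model with $\varepsilon=\infty$, the functor $\Phi^{\cO}_{g,r,d}$ is that of \cite[\S5.5]{CFGKS}, followed by forgetting the residual finite group action and pushing forward to $\Mbar_{g,r}$.
\end{enumerate}
\end{theorem}

We call $K_{g,r,d}:=K_{g,r,d}(\cO)$ the \newterm{fundamental factorization} and write $\Phi_{g,r,d}$ for its functor. Other choices of $\xi$ give descendants and twisted theories. Parts (1) and (2) are proved in \S\ref{ss:def}, and part (3) in \S\ref{ss:old}.

\section{Factorizations}\label{s:fact}

\subsection{Folding}\label{ss:fold}
Let $B$ be a smooth nice quotient stack with a line bundle $L$ and a section $W$ of $L$. As in \cite[\S2.1]{CFGKS}, let $\D^{\mathrm{co}}(B,W)$ be the coderived category of quasi-coherent factorizations, and let $\D(B,W)$ be the thick subcategory generated by the coherent ones. Each object of $\D(B,W)$ is a summand of a locally free factorization of finite rank.

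Let $B_0$ be the derived zero locus of $W$. It is the relative spectrum of the Koszul algebra $[L^{-1}\to\cO_B]$. A map to $B_0$ is a map to $B$ together with a nullhomotopy of $W$. An object of $\D^b_{\mathrm{qc}}(B_0)$ is represented by a bounded complex $(F,d)$ of quasi-coherent sheaves on $B$ with maps $\alpha\colon F^i\to F^{i-1}\otimes L$ such that $\alpha^2=0$ and $d\alpha+\alpha d=W$. Its \newterm{folding} is the factorization with components
\[
\bigoplus_lF^{-2l-1}\otimes L^l,\qquad \bigoplus_lF^{-2l}\otimes L^l
\]
and differential $d+\alpha$. If $F$ is acyclic, its canonical truncations filter it with quotients whose foldings are contractible. So we obtain an exact functor
\[
\fold\colon\D^b_{\mathrm{qc}}(B_0)\longrightarrow\D^{\mathrm{co}}(B,W).
\]
This construction is standard; see \cite{Pr,BRTV}, and \cite{FK} for the version with sheaves of dg algebras. We use three properties of it.
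\begin{itemize}
\item[(F1)] It sends coherent complexes to $\D(B,W)$, as one sees by filtering by cohomology sheaves. If $B$ is affine, it kills perfect complexes, because $\fold\cO_{B_0}$ is contractible.
\item[(F2)] It commutes with pullback and pushforward along maps $B'\to B$, and with tensor products, for which the potentials and the operators $\alpha$ add. This is immediate on bounded representatives with flat, respectively acyclic, terms.
\item[(F3)] Let $M\subseteq B$ be the zero locus of a section $\beta$ of a vector bundle, and let $\alpha$ be an $L$-valued cosection with $\alpha(\beta)=W$. Then $\fold\cO_M$ is the Koszul factorization $\{\alpha,\beta\}$.
\end{itemize}
We identify the zero loci of $W$ and $-W$ by changing the sign of $\alpha$.

\subsection{A finiteness theorem}
Let $M$ be a quasi-smooth stack of finite type with affine stabilizers. The following lemma lets us argue on affine charts.

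\begin{lemma}\label{l:thick}
Let $M_0\to M$ be a smooth cover by an affine derived scheme. Then $\cO_M$ lies in the thick subcategory generated by the complexes $p_*\cO_{M'}$, where $p\colon M'\to M$ is smooth and factors through $M_0$, and $M'$ is affine.
\end{lemma}

\begin{proof}
Extend the cover to a smooth hypercover $p_k\colon M_k\to M$ by affine derived schemes. Since $\cO_M$ is bounded, it is the limit of the semi-cosimplicial object $p_{k*}\cO$. The partial limit $A_n$ over $k\leq n$ lies in the thick subcategory in question. The fiber $J_n$ of $\cO_M\to A_n$ is bounded and lies in degrees $>n-c$, where $c$ depends only on $M$.

The stack $M$ is Gorenstein and has finite cohomological dimension. Hence there is a $c'$ such that $\Ext^i(F,\cO_M)=0$ for all $i>c'$ and all coherent sheaves $F$. The same vanishing holds for quasi-coherent sheaves, which are transfinite extensions of coherent ones. So $J_n\to\cO_M$ is zero for $n\geq c+c'$, and $\cO_M$ is a summand of $A_n$.
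\end{proof}

\begin{theorem}\label{t:finite}
Let $f\colon M\to B_0$ be a morphism. Suppose that $f$ is quasi-smooth outside a closed substack $Z\subseteq M$ which is proper over $B$. Let $\xi$ be a perfect complex on $M$.
\begin{enumerate}
\item The object $\fold f_*\xi$ is a direct summand of $\fold f_*F$ for some coherent complex $F$ supported on $Z$. In particular it lies in $\D(B,W)$.
\item It is unchanged when $M$ is replaced by an open neighborhood of $Z$, and it is a direct sum over the connected components of $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $e\colon M\setminus Z\to M$ be the inclusion, and let $\Gamma_Z\xi$ be the fiber of $\xi\to e_*e^*\xi$. Say that it lies in degrees $\geq c$. It is the filtered colimit of all coherent complexes $F_a$ that map to it, are supported on $Z$, and lie in degrees $\geq c$. Indeed, such complexes are compact among complexes in degrees $\geq c$, so the fiber of $\varinjlim F_a\to\Gamma_Z\xi$ receives no nonzero map from them. If that fiber were nonzero, a coherent subsheaf of its lowest cohomology sheaf would give one.

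Let $C_a$ be the cone of $F_a\to\xi$. These complexes are coherent and uniformly bounded below, with colimit $e_*e^*\xi$. Call a complex $A$ of finite Tor-amplitude on $M$ \emph{negligible} if for every $a$ there is an arrow $a\to b$ such that
\[
\fold f_*(A\otimes C_a)\longrightarrow\fold f_*(A\otimes C_b)
\]
is zero. Negligible complexes form a thick subcategory: in an exact triangle, compose an arrow that works for the third term with a later one that works for the first.

Let $p\colon M'\to M$ be smooth with $M'$ affine, and suppose that $M'\to B$ factors through a smooth affine chart $B'$ of $B$. We claim that $p_*\cO_{M'}$ is negligible. Choose a closed immersion of $M'$ into $U=B'\times\A^n$ over $B'$. It lifts to a closed immersion $h\colon M'\to U_0$. As $U_0\to B_0$ is smooth, $h$ is quasi-smooth away from $Z$. Put $E_a=h_*p^*C_a$. The colimit $E_\infty$ is the pushforward of a perfect complex along the quasi-smooth map $M'\setminus p^{-1}Z\to U_0$, so it has finite Tor-amplitude over $U_0$.

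By the derived Lazard theorem \cite[\S9.6.7]{Lu}, $E_\infty$ is a filtered colimit of perfect complexes that are uniformly bounded below. Maps out of the coherent complex $E_a$ commute with such colimits. Thus $E_a\to E_\infty$ factors through a perfect complex $P$. The map $P\to E_\infty$ lifts to some $E_b$. After enlarging $b$, the transition map $E_a\to E_b$ itself factors through $P$, so its folding is zero by (F1). Pushing forward from $U$ to $B$ proves the claim.

By Lemma~\ref{l:thick}, $\cO_M$ is negligible. Starting from $F_a=0$, we find a $b$ such that $\fold f_*\xi\to\fold f_*C_b$ is zero. Hence $\fold f_*\xi$ is a summand of $\fold f_*F_b$. The complex $f_*F_b$ is coherent because $Z$ is proper over $B$. This proves (1).

Applied to $M\setminus Z$ and the empty substack, (1) gives $\fold f_*e_*e^*\xi=0$. Therefore $\fold f_*\xi\cong\fold f_*\Gamma_Z\xi$, which implies (2).
\end{proof}

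\subsection{Comparisons}\label{ss:criterion}
Consider a diagram over $B_0$
\begin{equation}\label{e:corr}
M'\xleftarrow{\ p\ }M''\xrightarrow{\ j\ }M
\end{equation}
of quasi-smooth stacks of finite type, Deligne--Mumford over $B$, in which $j$ is a closed immersion. Write $f',f'',f$ for the maps to $B_0$. We make the following assumption.
\begin{itemize}
\item[$(*)$] The maps $f$ and $f'$ are quasi-smooth outside reduced closed substacks $Z\subseteq M$ and $Z'\subseteq M'$. Moreover $Z\subseteq M''$, and $p$ maps $Z$ isomorphically onto $Z'$.
\end{itemize}
Since $M$ and $M''$ are Gorenstein, $j^!\cO_M$ is a shifted line bundle. Suppose that we are given a shifted line bundle $\lambda$ on $M'$ and an isomorphism $p^*\lambda\cong j^!\cO_M$. The unit for $p$ and the counit for $j$ give a morphism
\[
\psi\colon f'_*\lambda\longrightarrow f''_*p^*\lambda\cong f_*j_*j^!\cO_M\longrightarrow f_*\cO_M .
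\]
Its formation commutes with base change along maps of smooth stacks, because these have finite Tor-dimension.

Suppose first that $B$ is a point and $W=0$. A map to $B_0$ is then a function $\alpha$ of degree $-1$. We can fold on the small \'etale site of $M$, and get a $2$-periodic complex of sheaves $(\cO_M,d+\alpha)$. It is locally a Koszul factorization, so its cohomology sheaves are coherent and supported on $Z$. For $z\in Z(\CC)$, the unit and counit define a map of \'etale stalks
\[
\psi_z\colon(\lambda,d+\alpha')_{p(z)}\longrightarrow(\cO_M,d+\alpha)_z.
\]
We call $z$ \newterm{good} if $\psi_z$ is a quasi-isomorphism.

This notion depends only on the diagram. Indeed, $\lambda$ and the isomorphism always exist near $z$. Two choices differ by a unit on $M''$, which lifts to a unit on $M$, so they change $\psi_z$ by an automorphism of its target. The notion is also unchanged if $\alpha$ and $\alpha'$ are multiplied by the same nonzero constant, as one sees by rescaling each cohomological degree.

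\begin{lemma}\label{l:nakayama}
Let $B$ be a point and $W=0$. The good points form an open subset of $Z$. If the diagram \eqref{e:corr} lies over a smooth algebraic stack $S$, then $z$ is good if and only if it is good for the fiber of the diagram over its image $s\in S(\CC)$.
\end{lemma}

\begin{proof}
\'Etale neighborhoods of $z$ in $Z\cong Z'$ lift to all three stacks, so we may assume that they are affine. We may also assume that $M'$ is closed in an affine scheme $U$ which is smooth over $S$. The smooth map $M\times_SU\to M$ has a section over $M''$, and this section extends \'etale locally to $M$. So we may assume that the whole diagram lies over $U$.

The cone of $\psi$ now folds to a $2$-periodic complex $E$ of $\cO_U$-modules. Its cohomology is coherent, because $Z\to U$ is a closed immersion. The point $z$ is good exactly when this cohomology vanishes at $z$, which is an open condition. By Nakayama's lemma it is equivalent to the vanishing of the derived fiber of $E$ at $z\in U$.

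The fiber diagram lies in the same way over the smooth algebraic space $U\times_Ss$, and its complex is the pullback of $E$. The two complexes have the same derived fiber at $z$.
\end{proof}

\begin{lemma}\label{l:global}
Let $B$ be arbitrary, and suppose that $Z$ is proper over $B$. If, for every $b\in B(\CC)$ with $W(b)=0$, all points of $Z_b$ are good for the fiber diagram, then $\fold\psi$ is an isomorphism.
\end{lemma}

\begin{proof}
By Theorem~\ref{t:finite}, the cone of $\fold\psi$ lies in $\D(B,W)$. Its endomorphism complex therefore has coherent cohomology sheaves. By Nakayama's lemma, the cone vanishes if all its derived fibers vanish. So by base change we may assume that $B$ is a point and $W=0$.

The \'etale sites of $M$, $M'$ and $Z$ have finite cohomological dimension for sheaves of $\CC$-vector spaces. Hence the cohomology of the folding of $R\Gamma(M,\cO_M)$ is computed by a convergent spectral sequence from the cohomology sheaves of $(\cO_M,d+\alpha)$. The same holds for $\lambda$ on $M'$. These sheaves are supported on $Z\cong Z'$, so both complexes may be replaced by their sheaf-theoretic restrictions to $Z$. There $\psi$ is induced by a map of complexes of sheaves whose folded stalks are the maps $\psi_z$.
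\end{proof}

\section{The fundamental factorization}\label{s:FF}

\subsection{The residue homotopy}\label{ss:res}
On $\fM$ there is an exact triangle
\[
R\pi_*\omega\longrightarrow R\pi_*\olog\xrightarrow{\ \mathrm{res}\ }\cO^{r}\longrightarrow R\pi_*\omega[1].
\]
The last map followed by the trace is the sum $\cO^r\to\cO$. So the sum of the residues $R\pi_*\olog\to\cO$ has a canonical nullhomotopy. On $R\pi_*\omega$, where the residues already vanish, this nullhomotopy is the trace $R\pi_*\omega\to\cO[-1]$.

On $\cM$, the pullback $u^*w$ is a section of $R\pi_*\olog\otimes L$ with residues $\ev_i^*w$. We obtain a nullhomotopy of $\ev^*W$, the \newterm{residue homotopy}, and hence a morphism
\[
f=(\ev,\st)\colon\cM\longrightarrow(\cY\times\Mbar_{g,r})_0 .
\]
This use of the residue theorem goes back to \cite{PV}. The next lemma is the derived form of the computation of the degeneracy locus of the cosection in \cite{CL,FJR}.

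\begin{lemma}\label{l:degeneracy}
The morphism $f$ is quasi-smooth outside $\cM_Z$.
\end{lemma}

\begin{proof}
Since $\fM$ and $\Mbar_{g,r}$ are smooth, it suffices to treat $\cM\to\cY_0\times\fM$. Fix a point $(C,u)$. Relative to $\cY\times\fM$, the tangent complexes of the source and the target are $R\Gamma(C,u^*T(-\Sigma))$ and $\CC[-1]$. Up to sign, the map between them is
\[
R\Gamma(C,u^*T(-\Sigma))\xrightarrow{\ u^*dw\ }R\Gamma(C,\omega)\longrightarrow\CC[-1].
\]
The first complex has no cohomology above degree one. So the morphism is quasi-smooth at $(C,u)$ exactly when this map is onto on $H^1$. By Serre duality, that fails exactly when $u^*dw=0$, that is, when $u$ maps to the critical locus.
\end{proof}

\begin{remark}\label{r:family}
The homotopy and the lemma use only a smooth family of targets over the curve, and a function on it with values in $\olog$. We apply them in this generality in \S\ref{ss:knorrer}.
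\end{remark}

\subsection{Definition of the kernel}\label{ss:def}

\begin{definition}
For a perfect complex $\xi$ on $\cM$, set
\[
K_{g,r,d}(\xi):=\fold f_*\xi\in\D^{\mathrm{co}}(\cY\times\Mbar_{g,r},-W).
\]
For $(g,r)=(0,2)$ we use the same definition with $\Mbar_{g,r}$ replaced by a point.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{t:main}, parts (1) and (2)]
The stack $\cY\times\Mbar_{g,r}$ is separated over $B\Gm$, so $\cM_Z$ is proper over it by Lemma~\ref{l:proper}. By Lemma~\ref{l:degeneracy}, Theorem~\ref{t:finite} applies. Thus $K_{g,r,d}(\xi)$ lies in the thick subcategory generated by coherent factorizations whose components are supported on $f(\cM_Z)$.

This support is proper over $B\Gm\times\Mbar_{g,r}$. So for $F\in\D(\cY,W)$ the pushforward of $F\otimes K_{g,r,d}(\xi)$ lies in
\[
\D(B\Gm\times\Mbar_{g,r},0)\simeq\D^b_{\mathrm{coh}}(\Mbar_{g,r}).
\]
This proves (1). The first part of (2) is Theorem~\ref{t:finite}(2). The second holds because, for $\varepsilon=\infty$, the stack $\Sec(\cX)$, the stability condition and the map $f$ are defined in terms of $(\cX,L,w)$ alone.
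\end{proof}

\subsection{Gluing}
Orbifold nodes require a small enlargement of the kernel. Let $m_i$ be the order of the $i$-th marking, and let $\LL_i$ be the cotangent line of the orbicurve along the chosen section. Put
\[
\rho_i=\bigoplus_{a=0}^{m_i-1}\LL_i^{a},\qquad \widehat K_{g,r,d}=K_{g,r,d}(\rho_1\otimes\dots\otimes\rho_r).
\]
This contains $K_{g,r,d}$ as a summand, and equals it if $X$ has trivial stabilizers.

Let $\inv\colon\cI\to\cI$ be induced by inverting the automorphism in $IX$ and acting by $-1\in\Gm$. Then $\inv^*w=-w$. To \newterm{contract} two markings of a kernel, pull it back along $(\mathrm{id},\inv)\colon\cI\to\cI\times_{B\Gm}\cI$, where the two potentials cancel, and push forward along $\cI\to B\Gm$.

Let $\tau$ be a stable graph with one oriented edge. Let $\iota\colon\Mbar_\tau\to\Mbar_{g,r}$ be its gluing map, where $\Mbar_\tau$ is the product over the vertices. Let $\tau_k$ be obtained by subdividing the edge with $k$ vertices of genus zero. Define
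\[
G_k=\bigoplus_{\sum d_v=d}\ \Big(\text{contraction of }\ \boxtimes_{v\in\tau_k}\widehat K_{g_v,r_v,d_v}\ \text{ along all edges of }\tau_k\Big).
\]

\begin{theorem}\label{t:glue}
For any target, $G_k$ lies in $\D(\cY\times\Mbar_\tau,-W)$ and vanishes for $k\gg0$. The object $\iota^*\widehat K_{g,r,d}$ has a finite filtration whose graded pieces have direct sum $\bigoplus_{k\geq0}G_k[-k]$. In particular,
\[
[\iota^*\widehat K_{g,r,d}]=\sum_{k\geq0}(-1)^k[G_k]
\]
in the Grothendieck group with integer coefficients.
\end{theorem}

\begin{proof}
We begin with the inclusion--exclusion argument of Givental and Lee \cite{Lee}. Let $\fM^c$ be the stack of ordinary prestable curves, and let $\mathfrak D=\fM^c\times_{\Mbar_{g,r}}\Mbar_\tau$. The maps $\fM\to\fM^c\to\Mbar_{g,r}$ are flat. A curve in $\mathfrak D$ has an ordered chain of nodes joining the two branches of the distinguished node of its stabilization. If $t_0,\dots,t_n$ are their smoothing parameters, then $\mathfrak D$ is locally $\{t_0\cdots t_n=0\}$. The gluing map $\fM^c_{\tau_k}\to\mathfrak D$ is locally the disjoint union of the $(k+1)$-fold intersections of the branches of this divisor. Thus $\cO_{\mathfrak D}$ has a right resolution whose $k$-th term is the pushforward of $\cO_{\fM^c_{\tau_k}}$, with signs given by the ordering. It is finite on quasi-compact open substacks.

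Pull this resolution back to $\fM$. There $t_j=s_j^{m_j}$, where $m_j$ is the order of the node \cite{Ol}. Number the $k+1$ chosen nodes $0,\dots,k$, and filter the $k$-th term by monomials in their parameters $s_j$. The graded pieces are the line bundles
\[
\bigotimes_{j=0}^k(\LL_j^+\otimes\LL_j^-)^{a_j},\qquad 0\leq a_j<m_j,
\]
on the reduced locus $\{s_0=\dots=s_k=0\}$. Here $\LL_j^\pm$ are the cotangent lines of the two branches.

Let $\fN_k$ be the smooth stack of orbicurves indexed by the vertices of $\tau_k$, with equal orders at the two ends of each edge. Gluing identifies it with the product of the $k+1$ nodal gerbes over that reduced locus. The band $\mu_{m_j}$ acts on $\LL_j^+$ and $\LL_j^-$ by inverse faithful characters. So the direct sum of the graded pieces is the pushforward from $\fN_k$ of $\bigotimes_j\rho_j^+\otimes\rho_j^-$.

Now pull back to $\cM$, tensor with $\rho_1\otimes\dots\otimes\rho_r$, push forward and fold. This is an exact functor, and by base change it sends the structure sheaf to $\iota^*\widehat K_{g,r,d}$. It remains to show that it sends the direct sum just described to $G_k$. The finiteness assertions then follow from Theorem~\ref{t:finite}, applied to $\cM\times_\fM\fN_k$.

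A nodal curve $C$ is the pushout of its partial normalization $C'$ along the nodes. At each node the two branches give inverse bands and opposite trivializations of $\olog$. Hence
\[
\Sec(\cX)\times_\fM\fN_k\cong\Big(\prod_{v}\Sec_v(\cX)\Big)\times_{(\cI\times\cI)^{k+1}}\cI^{k+1},
\]
with products taken over $B\Gm$. For a GLSM, we restrict here to maps without base points at the nodes and markings. Stability is checked on each vertex, and degrees add. By (F2) and Theorem~\ref{t:finite}(2), we are done once the residue homotopies of $C$ and $C'$ are known to agree on this stack.

Both are obtained by applying to $u^*w$ a nullhomotopy, defined over $\fN_k$, of the sum of the $r$ residues $R\pi_*\olog_C\to\cO$. Two such nullhomotopies differ by a homomorphism $R^1\pi_*\olog_C\to\cO$. Since $R^1\pi_*\omega_{C'}\to R^1\pi_*\olog_C$ is onto, it suffices to compare them on $R\pi_*\omega_{C'}$. There both are the trace of $C'$.
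\end{proof}

\section{Comparisons with other constructions}\label{s:comp}

\subsection{Comparison with convex hybrid models}\label{ss:old}
Consider a convex hybrid model with $\varepsilon=\infty$. We use the notation of \cite[\S5.1]{CFGKS}, where the fundamental factorization is the Koszul factorization $\{-\alpha,\beta\}$ on $[\square/\CC^*_R]$.

\begin{proposition}\label{p:old}
The derived zero locus of $\beta$ in $[\square/\CC^*_R]$ is $\cM\times_{B\Gm}B\CC^*_R$, and $\alpha$ represents the residue homotopy. Thus $\{-\alpha,\beta\}$ is the folding of the structure sheaf of this zero locus.
\end{proposition}

\begin{proof}
All the maps below are $\CC^*_R$-equivariant, so we work before taking the quotient. Let $\mathfrak B$ be the stack of orbicurves with a $\Gamma$-bundle whose associated $\Gm$-bundle is identified with $\olog$. Let $\cV$ be the associated vector bundle with fiber $V$. The derived moduli space is open in $\tot(R\pi_*\cV)$ over $\mathfrak B$.

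The construction of $\square$ starts from an open substack $U\subseteq\tot A_1$ of a vector bundle over $\mathfrak B$, and a resolution $[\bar A\to\bar B]$ of $R\pi_*\cV$ on $U$. The derived zero locus of $\beta$ in $\tot\bar A$ is therefore $U\times_{\mathfrak B}\tot(R\pi_*\cV)$. The space $\square$ is open in the zero locus of a transverse section $\zeta$. On this fiber product, $\zeta$ is the difference of the two maps to $\tot A_1$. So the derived zero locus of $\beta$ in $\square$ is open in $U\times_{\tot A_1}\tot(R\pi_*\cV)$, and hence in $\tot(R\pi_*\cV)$. Its points are the stable LG maps, by the proof of \cite[Lemma 5.1.5]{CFGKS}.

Conditions 1 and 3 of \cite[\S3.2]{CFGKS} say that the evaluation map and the potential on $\square$ extend ours. They also identify the complex $E_n$ of that section, the fiber of $\Sym^nR\pi_*\cV\to\cO^r$, with its cochain model. The morphism $E_n\to\cO[-1]$ defined there is the map on fibers over $\cO^r$ induced by
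\[
w\colon\Sym^nR\pi_*\cV\longrightarrow R\pi_*\olog,
\]
followed by the trace. It is thus the pullback of the nullhomotopy of \S\ref{ss:res}. Condition 2 says that $\alpha$ is a cochain representing it. Evaluating on the tautological section shows that $\alpha$ represents the residue homotopy. The last assertion is (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(3)]
By the proposition and (F2), the pushforward of $\{-\alpha,\beta\}$ under $(\ev,\st)$ is the base change of $K_{g,r,d}$ along $B\CC^*_R\to B\Gm$. Now apply the projection formula.
\end{proof}

\subsection{Comparison of Kn\"orrer equivalent targets}\label{ss:knorrer}

\begin{definition}\label{d:knorrer}
A \newterm{Kn\"orrer correspondence} between LG orbifolds $(X',w')$ and $(X,w)$ is an equivariant diagram
\[
X'\xleftarrow{\ q\ }X''\xrightarrow{\ i\ }X,
\]
with $q$ smooth and representable and $i$ a closed immersion, such that:
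\begin{enumerate}
\item $i^*w=q^*w'$, and the codimension of $i$ is the relative dimension of $q$;
\item $\Crit(w)\subseteq X''$, and $q$ maps $\Crit(w)$ isomorphically onto $\Crit(w')$;
\item the normal bundle $N_i$ has an equivariant filtration by subbundles with associated graded $q^*N$, for an equivariant vector bundle $N$ on $X'$.
\end{enumerate}
\end{definition}

Let $T_q$ be the relative tangent bundle of $q$. At a critical point, the Hessian of $w$ pairs $T_q$ to zero with $T_{X''}$ by (1). It therefore induces a pairing
\begin{equation}\label{e:hess}
T_q\otimes N_i\longrightarrow L.
\end{equation}
This pairing is perfect. Indeed, a vector in its left kernel is tangent to $\Crit(w)$ and killed by $dq$, so it is zero by (2).

The correspondence induces a diagram $\cY'\leftarrow\cY''\to\cY$, whose maps we again call $q$ and $i$. Put
\[
\phi=i_*q^*\colon\D(\cY',W')\longrightarrow\D(\cY,W).
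\]
Near a critical point there are \'etale coordinates in which $w=w'(z)+\sum x_ky_k$, $X''=\{y=0\}$ and $q=z$. So $\phi$ is locally the Kn\"orrer equivalence. Globally we assume no retraction of $X$ to $X'$, no section of $q$, and no linear structure on the fibers.

\begin{theorem}\label{t:knorrer}
Given a Kn\"orrer correspondence, let $K'$ and $\Phi'$ denote the kernels and functors of $(X',w')$. On its moduli space put
\[
\lambda=\det(Q)[-\rank Q],\qquad Q=R\pi_*\big(u^*N(-\Sigma)\big).
\]
Then, for all $g,r,d$ with $2g-2+r>0$,
\[
q_*i^*K_{g,r,d}\cong K'_{g,r,d}(\lambda)\qquad\text{and}\qquad \Phi_{g,r,d}\circ\phi\cong\Phi'^{\,\lambda}_{g,r,d}.
\]
\end{theorem}

To prove the theorem we set up a diagram \eqref{e:corr} over $B=\cY'\times\Mbar_{g,r}$. Let $M'=\cM'$ be a moduli space for $X'$ as in \S\ref{ss:moduli}. Shrink the moduli space $\cM$ for $X$ so that
\[
M'':=\cM\times_{\Sec(\cX)}\Sec(\cX'')
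\]
maps into $M'$. Put $M=\cM\times_\cY\cY''$. Thus $M$ parametrizes maps to $\cX$ whose markings lie on $\cX''$.

By Definition~\ref{d:knorrer}(1) the residue homotopies are compatible, so the diagram lies over $B_0$. Assumption $(*)$ follows from Definition~\ref{d:knorrer}(2), Lemma~\ref{l:degeneracy} and the smoothness of $\cY''\to\cY'$. By base change, $q_*i^*K_{g,r,d}$ is the folding of the pushforward of $\cO_M$.

\begin{lemma}\label{l:det}
There is an isomorphism $j^!\cO_M\cong p^*\lambda$.
\end{lemma}

\begin{proof}
The normal complex of $j$ is $Q''=R\pi_*(u^*N_i(-\Sigma))$. By Definition~\ref{d:knorrer}(3) it has the same rank and determinant as $p^*Q$. We use deformation to the normal bundle, as in the proof of Grothendieck's formula in \cite{GR}.

Deform $X$ to the normal bundle of $X''$, and take moduli spaces relative to $\A^1$. This gives a closed immersion of $M''\times\A^1$ into a quasi-smooth stack, equivariant for the scaling of $\A^1$. Near $M''$, it is $j$ at $t=1$ and the zero section of $\tot Q''$ at $t=0$. An equivariant line bundle on $M''\times\A^1$ is generated by its lowest weight part, so it has isomorphic fibers at $0$ and $1$. We may therefore replace $j$ by the zero section of $\tot Q''$.

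That immersion is pulled back from the smooth classical stack of orbicurves with a vector bundle. There, its relative dualizing complex is $\det(Q'')[-\rank Q'']$ by the usual Koszul computation; see the discussion of the canonical complex of a quasi-smooth stack in \cite{HL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:knorrer}]
The second isomorphism follows from the first by the projection formula. For the first, Lemma~\ref{l:det} provides the morphism $\psi$ of \S\ref{ss:criterion}. We show that $\fold\psi$ is an isomorphism.

\emph{Step 1: fixing the curve.}
By Lemma~\ref{l:global}, and Lemma~\ref{l:nakayama} with $S=\Mbar_{g,r}$, it suffices to show that each point $z=(C,u)$ of $\cM_Z$ is good for the fiber of the diagram over its image in $\cY'$. By Lemma~\ref{l:nakayama} with $S=\fM$, we may also fix the curve $C$.

Let $X'_C\leftarrow X''_C\to X_C$ be the pullback of $\cX'\leftarrow\cX''\to\cX$ along $\olog\colon C\to B\Gm$. Near $z$, our three stacks now parametrize sections of these families. The sections are required to lie in $X''_C$ along $\Sigma$, and to have the same image there in $X'_C$ as $u$.

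\emph{Step 2: passing to the Hessian.}
Deform each of the three families to the normal bundle of the section given by $u$, with parameter $t\in\A^1$. The potentials vanish to second order along these sections, since a function of weight one vanishes on its critical locus. So $w/t^2$ and $w'/t^2$ extend over $t=0$. There the three families become vector bundles $T'\leftarrow T''\subseteq T$ on $C$, and the potentials become the Hessian quadratic forms.

By Remark~\ref{r:family}, taking sections gives a diagram \eqref{e:corr} over $\A^1$. We check $(*)$. The pairing \eqref{e:hess} is perfect for every $t$. At $t=0$ this shows, by linear algebra, that the radical of the Hessian of $w$ lies in $T''$ and maps isomorphically onto that of $w'$. For all $t$ it shows that the relative critical locus of $w/t^2$, intersected with the middle family, is \'etale over that of $w'/t^2$. This \'etale map is an isomorphism over each $t$, hence an isomorphism. Together with Lemma~\ref{l:degeneracy}, this gives $(*)$.

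The point $z$ extends to a section over $\A^1$. For $t\neq0$ the fiber is the original diagram with rescaled potentials. By Lemma~\ref{l:nakayama}, if $z$ is good for the fiber at $t=0$, it is good for the fiber at some $t\neq0$, and so for the original diagram. We may thus assume that the targets are vector bundles and the potentials are quadratic.

\emph{Step 3: splitting the bundles.}
The bundle $T$ is filtered by $T_q\subseteq T''\subseteq T$, with quotients $T_q$, $T'$ and $N_i$. Apply the Rees construction, giving the linear coordinates $x$, $v$, $y$ on these quotients the weights $1$, $3$, $4$. The form $w$ has terms only of the types $xy$, $vv$, $vy$ and $yy$. Their weights are $5$, $6$, $7$ and $8$. So $w/t^5$ and $w'/t^5$ extend over $t=0$. There $w'$ becomes zero and $w$ becomes the pairing
\[
T_q\otimes N_i\longrightarrow\olog
\]
on $T_q\oplus T'\oplus N_i$. The argument of Step 2 reduces us to this case.

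\emph{Step 4: the split case.}
Put $P=R\Gamma(C,T_q)$ and $Q=R\Gamma(C,N_i(-\Sigma))$. Then
\[
M''=M'\times\tot P,\qquad M=M'\times\tot P\times\tot Q.
\]
The function $\alpha$ is the Serre duality pairing $P\otimes Q\to\CC[-1]$, and its nullhomotopy on $M''$ is given by linearity in $Q$. Replace $P$ and $Q$ by their cohomology and choose dual bases. Then $\psi$ is the tensor product of the identity of $\cO_{M'}$ with maps of the following two types. In both, $M'$ is a point, $M=\Spec\CC[x,\theta]$ with $\deg x=0$, $\deg\theta=-1$ and $d=0$, and $\alpha=x\theta$. The cohomology of $(\CC[x,\theta],x\theta)$ is spanned by $\theta$.
\begin{itemize}
\item For the pairing of $H^0(P)$ with $H^1(Q)$, we have $M''=\Spec\CC[x]$. The counit is the inclusion of the ideal $\CC[x]\theta$. So $\psi(1)=\theta$.
\item For the pairing of $H^1(P)$ with $H^0(Q)$, we have $M''=\Spec\CC[\theta]$. The counit is the connecting map of
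\[
0\to\CC[x,\theta]\xrightarrow{\ x\ }\CC[x,\theta]\to\CC[\theta]\to0.
\]
After folding, it sends $1$ to $\pm\alpha/x$. So $\psi(1)=\pm\theta$.
\end{itemize}
Both maps are quasi-isomorphisms, and hence $z$ is good.
\end{proof}

\begin{remark}
A vector bundle pulled back from $\fM$ can be trivialized compatibly on the diagram near $z$. So the same proof applies after twisting both sides by such a bundle. This covers descendants and the kernels $\widehat K$.
\end{remark}

\subsection{Comparison with Gromov--Witten theory}
Let $(X,w)$ be an LG orbifold whose critical locus $Z$ is smooth. By Theorem~\ref{t:main}(2) we may treat one component at a time, so we assume that $Z$ is connected. A finite cover of $\Gm$ acts trivially on $Z$. The normal bundle therefore splits by charge as
\[
N_{Z/X}=\bigoplus_{c\in\QQ}N_c.
\]
The Hessian of $w$ pairs $N_c$ perfectly with $N_{1-c}$. In particular it is a nondegenerate quadratic form on $N_{1/2}$.

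\begin{proposition}\label{p:MB}
There is a Kn\"orrer correspondence between $(Z,0)$ and an invariant open neighborhood of $Z$ in $(X,w)$ if and only if $N_{1/2}$ has an isotropic subbundle $\Lambda$ of half its rank. In that case one can take
\[
N=N_{1/2}/\Lambda\ \oplus\bigoplus_{c<1/2}N_c .
\]
\end{proposition}

\begin{proof}
Given a correspondence, $T_q|_Z$ is a graded isotropic subbundle of $N_{Z/X}$ of half its rank. Its part of charge $1/2$ is the required $\Lambda$.

Conversely, let $X^+$ be the locus attracted to $Z$ by the action. By the Bia{\l}ynicki-Birula theorem for Deligne--Mumford stacks \cite{AHR}, it is smooth and locally closed in $X$. Moreover it is affine over $Z$, and \'etale locally on $Z$ it is a graded affine space with tangent space $\bigoplus_{c>0}N_c$. Shrink $X$ so that $X^+$ is closed.

Inside $X^+$, impose the vanishing of all local functions of charge in $(0,1/2)$. The functions of charge $1/2$ on the resulting substack form the bundle $N_{1/2}^\vee$. Impose also the vanishing of those that annihilate $\Lambda$. This defines a closed substack $X''$, smooth over $Z$, whose fibers have tangent space $\Lambda\oplus\bigoplus_{c>1/2}N_c$. Its relative dimension equals its codimension.

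All fiber coordinates on $X''$ have charge at least $1/2$. So $w|_{X''}$, which has charge one, consists of linear terms and a quadratic form on $\Lambda$. The linear terms vanish because $Z$ is critical, and the quadratic form vanishes because $\Lambda$ is isotropic. This gives conditions (1) and (2) of Definition~\ref{d:knorrer}.

Finally, $N_i$ is a graded projective module over a nonnegatively graded algebra with degree zero part $\cO_Z$. Filter it by the submodules generated in degrees $\leq n$. The associated graded is the pullback of $N_i|_Z=N$, which gives condition (3).
\end{proof}

Thus Theorem~\ref{t:knorrer} removes the potential whenever $\Lambda$ exists. If $\Gm$ itself acts trivially on $Z$, no further hypothesis is needed.

\begin{corollary}\label{c:GW}
Let $(X,w)$ be an LG orbifold whose critical locus $Z$ is smooth and connected, and suppose that the action of $\Gm$ on $Z$ is trivial. Let $\phi$ be defined by the attracting locus of $Z$, and let $N=\bigoplus_{c\leq0}N_c$. Then for all $g,r,d$ with $2g-2+r>0$, and every $F\in\D^b_{\mathrm{coh}}((IZ)^r)$,
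\[
\Phi_{g,r,d}(\phi F)\cong\st_*(\ev^*F\otimes\lambda),
\]
naturally in $F$. The right side is computed on the derived stack of twisted stable maps to $Z$, with sections of the gerbe markings.
\end{corollary}

\begin{proof}
The charges are integers, so $N_{1/2}=0$ and Proposition~\ref{p:MB} applies with $X''=X^+$. Since $\cZ=Z\times B\Gm$, the moduli space of $(Z,0)$ is the product of $B\Gm$ with the derived stack of twisted stable maps to $Z$. Its residue homotopy is trivial. So $K'_{g,r,d}(\lambda)$ corresponds to the coherent complex $(\ev,\st)_*\lambda$, and the result follows from Theorem~\ref{t:knorrer}.
\end{proof}

\begin{example}
Let $Z$ be the zero locus of a transverse section $s$ of a vector bundle $E^\vee$ on a smooth projective Deligne--Mumford stack $Y$. Take $X=\tot E$, with $\Gm$ scaling the fibers, and let $w$ be the pairing with $s$. Then $X''=\tot E|_Z$ and $N=N_{Z/Y}$, and $\phi$ is the equivalence of Isik, Shipman and Hirano \cite{Hi}. When $Y$ is a smooth variety and a convex GIT quotient of a vector space, the invariants are compared in cohomology in \cite[\S6.1]{CFGKS}. The virtual cycles are compared, up to sign, in \cite{CL,KO,CJW,Pi}. At the level of functors, the shifted line bundle $\lambda$ takes the place of that sign.
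\end{example}

\end{document}
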